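\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\K{{\mathcal K}}
\def\N{{\mathcal N}}
\def\sD{{\mathsf D}}
\def\sE{{\mathsf E}}

\begin{document}

\title[First integrals of the Cremona action]
{First integrals and invariant hypersurfaces of the Cremona action
on point sets in $\P^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A set of $n$ ordered points in the complex projective plane can be changed
in two elementary ways. The points can be permuted, and they can be moved
by the quadratic Cremona transformation centered at three of them. These
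operations generate an action of a Coxeter group $W_n$, by birational
maps, on the $(2n-8)$-dimensional moduli space of point sets. This is
Coble's Cremona action [Co], [D-O].

The group $W_n$ is finite for $n\le 8$. For $n=9$, its translations give
the elliptic Painlev\'e equations [S], [K], and the $j$-invariant of the
cubic through the nine points is preserved. For $n\ge 10$, the group
contains {\em hyperbolic} elements: elements of spectral radius greater
than $1$ on the Picard lattice of the blow-up. The simplest is the Coxeter
element, a quadratic transformation followed by a cyclic shift of the
points.

A {\em first integral} of a birational map is a nonconstant invariant
rational function. By a theorem of Amerik and Campana [A-C], a map over
$\C$ has a Zariski dense orbit if and only if it has no first integral.
In dimension greater than two, exponential growth of degrees does not
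exclude first integrals. Their existence is in general hard to decide,
since their degrees are not bounded in advance.

The problem is solved here for every element of $W_n$ and every
$n\ge 10$. An element has a Zariski dense orbit if and only if it is
hyperbolic and none of its powers fixes a conjugate of the root system
$\sD_4$. In particular, the Coxeter element always has a dense orbit.

More precisely, all first integrals of the powers of a hyperbolic element
are determined. After a change of marking, together with the constants
they form the function field of the moduli space of marked del Pezzo
surfaces of some degree, or of $M_{0,k}$, or they do not exist. Hyperbolic
elements with first integrals do occur: for $n=10$, there is one with six
independent integrals. The periodic hypersurfaces are also classified.
Apart from those defined by first integrals, only two kinds are possible:
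the locus where a root is represented by a $(-2)$-curve, and the locus
where ten of the points lie on a cubic in some marking. The exact
statements are in Section \ref{results}.

The argument has a numerical part and a geometric part. In Section
\ref{forms}, a quadratic form is attached equivariantly to each divisor on
the moduli space. In Section \ref{analysis}, the points are specialized to
a nonsingular cubic and translated along it with arbitrary integral
speeds. The resulting complete curves show that the form is semidefinite,
up to a correction proportional to the multiplicity of the divisor along
the locus of points on a cubic. The main step is to prove that this
multiplicity vanishes for a periodic divisor, with the exception just
mentioned. The semidefinite forms which remain are then classified.

Specialization to a cubic goes back to Nagata [Nag]. The complete curve
obtained by translating all the points with the same speed was used by
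G\"ottsche and Pandharipande in their study of rational curves on
blow-ups [G-P]. For $n\le 8$, the relation between $\sD_4$ subsystems and
cross-ratios, and between divisors and squares of roots, appears in [Nar]
and [H-K-T]. The line bundle attached to the invariant form of a root
system on a power of an elliptic curve is studied in [L].

The action of the whole group $W_n$ was investigated by Hirschowitz [Hi],
and its finite orbits by Cantat and Dolgachev [C-D]; no novelty is claimed
for the absence of invariants of the whole group. Fixed points of single
hyperbolic elements were constructed by McMullen [M], and related
dynamical systems of indefinite type by Takenawa [T]. A birational map
without first integrals has only finitely many invariant hypersurfaces
[Ca]. The closest analogue of our results that we know is due to Cantat
and Loray [C-L], who exclude invariant curves for hyperbolic mapping
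classes acting on affine cubic surfaces.

\section{Notation and background material}
\label{background}

We work over $\C$ and fix $n\ge 10$. For $3\le m\le n$, let $\Lambda_m$ be
the lattice with orthogonal basis $H,E_1,\dots,E_m$, where $H^2=1$ and
$E_i^2=-1$. Let
$$K_m=-3H+E_1+\dots+E_m,\qquad K=K_n.$$
The simple roots are $\alpha_0=H-E_1-E_2-E_3$ and $\alpha_i=E_i-E_{i+1}$
for $1\le i<n$. The reflections $s_i(y)=y+(y\cdot\alpha_i)\alpha_i$ with
$i<m$ generate the Coxeter group $W_m$. Let $W=W_n$. A {\em root} is an
element of $W\alpha_1$. The space
$$V=(\Lambda_n\otimes\R)/\R K$$
is dual to $K^\perp\otimes\R$ and has basis $E_1,\dots,E_n$. Its elements
are written $u=\sum u_iE_i$. Note that $H=\frac13\sum E_i$ in $V$. A real
class $y=dH-\sum_{i\le m} m_iE_i$ is {\em dominant} (for $W_m$) if
$$m_1\ge\dots\ge m_m,\qquad d\ge m_1+m_2+m_3.$$
This condition depends only on $y$ modulo $K_m$.

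Let $\K$ be the field of $PGL_3$-invariant rational functions of
$(x_1,\dots,x_n)\in(\P^2)^n$. For $i\ge1$, let $s_i$ exchange $x_i$ and
$x_{i+1}$. To define the action of $s_0$, move $x_1,x_2,x_3$ to the
coordinate points and apply $[X:Y:Z]\mapsto[YZ:XZ:XY]$ to the other
points. Two classical facts will be used ([Nag], [D-O, Chapter VI]).
First, these rules define an action of $W$ on $\K$. Second, on the blow-up
of very general points, $gH,gE_1,\dots,gE_n$ are the classes of a
blow-down to $\P^2$ for every $g\in W$. In particular, $gH\cdot E_i\ge0$.

A class, divisor or function is {\em periodic} for $w\in W$ if it is fixed
by a positive power of $w$.

\begin{lem}\label{dominant}
{\rm (i)} A class $y\in\Lambda_m\otimes\R$ with $y^2>0$ and $y\cdot H>0$
has a dominant $W_m$-translate.

{\rm (ii)} Let $w\in W$ have spectral radius $\lambda>1$. There are
isotropic eigenvectors $\xi^\pm\in K^\perp\otimes\R$, with eigenvalues
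$\lambda^{\pm1}$, such that $g\xi^\pm\cdot E_i\ge0$ for all $g\in W$ and
all $i$. The class $\xi^++\xi^-$ has positive square and positive degree.
\end{lem}
\begin{proof}
Only finitely many lattice vectors of square $1$ have bounded positive
product with $y$. Hence there is a translate of least degree, and we may
order its multiplicities. Since $s_0$ changes the degree by
$d-m_1-m_2-m_3$, this translate is dominant.

In signature $(1,n)$, the eigenvalues $\lambda^{\pm1}$ are simple, their
eigenvectors are isotropic, and the other eigenvalues have modulus $1$. As
$H$ is orthogonal to no isotropic vector, the limits
$\xi^\pm=\lim\lambda^{-N}w^{\pm N}H$ are nonzero. They have the stated
properties.
\end{proof}

The following finite root systems will be called {\em standard}:
\begin{align*}
\sD_k&=\{\pm(E_i-E_j),\ \pm(H-E_1-E_i-E_j):\ 2\le i<j\le k+1\},
&&4\le k<n,\\
\sE_m&=W_m\alpha_1,&&5\le m\le8.
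\end{align*}
Each contains $\sD_4$. For $j\ge5$, let $a_j$ be the cross-ratio of the
lines joining $x_1$ to $x_2,x_3,x_4,x_j$, and let $b_j$ be the cross-ratio
of the lines joining $x_2$ to $x_1,x_3,x_4,x_j$. These $2n-8$ functions
freely generate $\K$. Define
$$\K(\sD_k)=\C(a_5,\dots,a_{k+1}),\qquad
\K(\sE_m)=\C(a_5,b_5,\dots,a_m,b_m).$$
These are the function fields of $M_{0,k}$ and of the moduli space of
marked del Pezzo surfaces of degree $9-m$.

\section{Divisors and quadratic forms}
\label{forms}

\begin{nota}
Remove from $(\P^2)^n$ all intersections of two distinct diagonals
$\{x_i=x_j\}$, and blow up the diagonals. Call the result $Y=Y_n$. Let
$\Delta_{ij}$ be the exceptional divisors and $h_i$ the pull-backs of the
hyperplane classes. Let $L_{ijk}$ be the strict transform of the locus
where $x_i,x_j,x_k$ are collinear.

From now on, a {\em divisor} is a $PGL_3$-invariant prime divisor of $Y$.
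It is either some $\Delta_{ij}$ or the strict transform of an invariant
irreducible hypersurface. If $D$ has class
$\sum d_ih_i-\sum_{i<j}\mu_{ij}\Delta_{ij}$, define a quadratic form on
$V$ by
$$q_D(u)=3\sum_i d_iu_i^2-\sum_{i<j}\mu_{ij}(u_i-u_j)^2.$$
The associated bilinear form is also denoted by $q_D$. Set
$\mu_{ji}=\mu_{ij}$.
\end{nota}

The form determines the class, since
\begin{equation}\label{entries}
q_D(E_j,H)=d_j,\qquad q_D(E_j,E_i)=\mu_{ij}\quad(i\ne j).
\end{equation}
If the points other than $x_j$ are fixed and distinct, then $x_j$ varies
in their blow-up. The class of $D$ restricts on this surface to
$c_j=d_jH-\sum_{i\ne j}\mu_{ij}E_i$. By (\ref{entries}),
\begin{equation}\label{fiber}
c_j\cdot y=q_D(E_j,y)\quad\text{whenever } y\cdot E_j=0.
\end{equation}
The class of $L_{ijk}$ is
$h_i+h_j+h_k-\Delta_{ij}-\Delta_{ik}-\Delta_{jk}$. Therefore the forms of
$\Delta_{ij}$ and $L_{ijk}$ are $(\alpha\cdot u)^2$, with $\alpha=E_i-E_j$
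and $\alpha=H-E_i-E_j-E_k$ respectively.

Given two divisors, some four of the points form a projective frame at the
general point of both. The corresponding open set of $Y$ is the product of
$PGL_3$ and a model of $\K$. Hence distinct divisors define distinct
valuations of $\K$.

\begin{lem}\label{equivariant}
The group $W$ permutes these valuations, and $q_{gD}(gu)=q_D(u)$ for all
$g\in W$.
\end{lem}
\begin{proof}
Only $s_0$ has to be considered. Let $S$ be the blow-up of $\P^2$ in the
coordinate points. Up to subsets of codimension $2$, the locus in $Y$
where $x_1,x_2,x_3$ are the coordinate points is the blow-up of $S^{n-3}$
along its diagonals. There $s_0$ acts by the automorphism of $S$ which
exchanges each exceptional curve with the opposite line. Thus $s_0$
permutes the divisors other than $\Delta_{12},\Delta_{13},\Delta_{23}$ and
$L_{123}$. It fixes $\Delta_{kl}$ for $k,l\ge4$. It exchanges
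$\Delta_{1k}$ with $L_{23k}$ for $k\ge4$, and similarly for the indices
$2$ and $3$.

Let $\tau$ be the transposition $(1\,4)$. Then
$s_0=\tau s_0\tau s_0\tau$ in $W$. Applying the five factors in turn gives
\begin{gather*}
\Delta_{12}\mapsto\Delta_{24}\mapsto L_{134}\mapsto L_{134}
\mapsto\Delta_{24}\mapsto\Delta_{12},\\
L_{123}\mapsto L_{234}\mapsto\Delta_{14}\mapsto\Delta_{14}
\mapsto L_{234}\mapsto L_{123}.
\end{gather*}
By symmetry, $s_0$ also fixes $\Delta_{13}$ and $\Delta_{23}$. The first
assertion follows.

The second assertion has now been verified for all $\Delta_{ij}$ and for
the $L_{ijk}$ with at least two indices in $\{1,2,3\}$. These span
$Pic(Y)\otimes\Q$. A multiple of any $D$ therefore differs from a
combination of them by the divisor of a rational function. This function
lies in $\K$, because $PGL_3$ has no characters. Applying $s_0$ to the
relation proves the assertion for $D$.
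\end{proof}

The translates of $\Delta_{12}$ are called {\em root divisors}. Since
$\Delta_{12}$ is the only divisor in its class, $g\Delta_{12}$ depends
only on $\pm g\alpha_1$. For $\alpha=g\alpha_1$, it is denoted by
$D_\alpha$. If $D$ is not a root divisor, then all its translates are
strict transforms of hypersurfaces, so their multiplicities $\mu_{ij}$ are
non-negative. Hence
\begin{equation}\label{positive}
q_D(gE_i,gE_j)\ge0\qquad\text{for all } g\in W \text{ and } i\ne j.
\end{equation}

\begin{lem}\label{cross}
Let $R$ be a standard system. If $g\in W$ fixes every root of $R$, then
$g$ acts trivially on $\K(R)$.
\end{lem}
\begin{proof}
Write $[ijk]$ for the determinant of $x_i,x_j,x_k$. The cross-ratio
$a=[124][135]/([125][134])$ has divisor
$$(L_{124}+\Delta_{24})+(L_{135}+\Delta_{35})
-(L_{125}+\Delta_{25})-(L_{134}+\Delta_{34}).$$
Only divisors $D_\alpha$ with $\alpha\in\sD_4$ occur. The same is true for
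$1-a=\pm[123][145]/([125][134])$. If $g$ fixes $\sD_4$, it follows that
$ga=ca$ and $1-ga=c'(1-a)$ with $c,c'$ constant. So $c=1$. Each of the
given generators of $\K(R)$ is a cross-ratio of this kind, attached to a
copy of $\sD_4$ in $R$ with permuted indices.
\end{proof}

\section{Analysis of periodic divisors}
\label{analysis}

\subsection{Results}
\label{results}

The locus where $x_1,\dots,x_{10}$ lie on a cubic is a divisor. Its
translates are called {\em cubic divisors}. Let $R$ be a standard system.
A divisor $D$ is {\em of type $R$} if it is defined by a polynomial in the
generators of $\K(R)$, and the radical of $q_D$ is the annihilator of $R$
in $V$.

\begin{thm}\label{hyper}
Let $w\in W$ be hyperbolic. Let $D$ be a divisor whose class is periodic
for $w$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $D=D_\alpha$ for a periodic root $\alpha$.
\item[(ii)] $D$ is a cubic divisor.
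\item[(iii)] There are $g\in W$ and a standard system $R$ such that $gD$
is of type $R$ and all roots of $g^{-1}R$ are periodic.
\end{enumerate}
\end{thm}

\begin{thm}\label{integrals}
Let $w\in W$ be hyperbolic, and let $F\subset\K$ be the field of functions
periodic for $w$. Then $F\ne\C$ if and only if some $W$-translate of
$\sD_4$ consists of periodic roots. In that case $F=g^{-1}\K(R)$, where
$g\in W$, $R$ is a standard system, and all roots of $g^{-1}R$ are
periodic.
\end{thm}

\subsection{Points on a cubic}

The following facts are standard; see [Nag] and [Ha]. The proofs are
short and are included.

\begin{lem}\label{nef}
Let $X$ be the blow-up of $\P^2$ in $r$ distinct points of a nonsingular
cubic. Let $C\subset X$ be the strict transform of the cubic.

{\rm (i)} Let $y\in\Lambda_r\otimes\R$ be dominant, with $m_r\ge0$ and
$y\cdot C\ge0$. Then $y$ is nef. Moreover,
$y\cdot\Gamma\ge m_r\,C\cdot\Gamma$ for every irreducible curve $\Gamma$
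other than $C,E_1,\dots,E_r$.

{\rm (ii)} If the points are very general on the cubic, then every
irreducible curve on $X$ meets $C$.
\end{lem}
\begin{proof}
With $m_{r+1}=0$, we have
\begin{align*}
y={}&(d-m_1-m_2-m_3)H+(m_1-m_2)(H-E_1)\\
&+(m_2-m_3)(2H-E_1-E_2)+\sum_{j=3}^r(m_j-m_{j+1})(-K_j).
\end{align*}
The coefficients are non-negative, the first three classes are nef, and
$-K_j=C+E_{j+1}+\dots+E_r$. This proves (i). A curve disjoint from $C$
would give a relation $\O_C(d)\cong\O_C(\sum e_ip_i)$ with $d>0$. No such
relation holds for very general points $p_i$.
\end{proof}

\begin{lem}\label{strict}
Let $r\ge10$, and let $v\in K_r^\perp\otimes\R\subset\Lambda_r\otimes\R$
be dominant with $m_r>0$. If a class $c$ of positive degree is effective
on the blow-up of $r$ general points, then $c\cdot v>0$.
\end{lem}
\begin{proof}
By semicontinuity, $c$ is effective on the blow-up of $r$ very general
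points of a cubic. There $v$ is nef. By Lemma \ref{nef}, it is positive on
every irreducible curve except $C$. So either $c\cdot v>0$, or $c=-aK_r$
with $a>0$.

The second case does not occur. On the blow-up of nine very general
points, the cubic $C$ through them has square $0$. By Lemma
\ref{nef}(ii), $aC$ is the only member of $|-aK_9|$. It does not contain a
general tenth point.
\end{proof}

\subsection{The normal bundle of the cubic locus}

Set $s=n-9$. For $u\in V$, let $a=(\sum u_i)/s$. Then
$\tilde u=u-aK$ is the representative of $u$ in $K^\perp\otimes\R$, and
$\tilde u\cdot E_i=a-u_i$. The intersection form defines a quadratic form
on $V$:
$$\Theta(u)=\tilde u^2=sa^2-\sum u_i^2=9a^2-\sum(u_i-a)^2.$$

A point $x\in Y$ determines a subscheme $Z_x\subset\P^2$ of length $n$,
and these subschemes form a flat family. Let $U$ be the space of
nonsingular cubics, and let
$$B=B_n=\{(C,x)\in U\times Y:\ Z_x\subset C\}.$$
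The fiber of $B$ over $C$ is an open set of $C^n$.

\begin{lem}\label{normal}
The variety $B$ is nonsingular and irreducible. The projection $B\to Y$ is
an immersion of codimension $s$. Its normal bundle $\N$ has fibers
$$\N_{(C,x)}=H^0(\O_{Z_x}(3))/H^0(\O_C(3))=H^1(C,\O_C(3)(-Z_x)).$$
\end{lem}
\begin{proof}
The variety $B$ is the zero scheme of a section of a bundle with fibers
$H^0(\O_{Z_x}(3))$. The derivative of this section in the directions of
$Y$ is already surjective. At a reduced point of $Z_x$, move the point off
$C$. At a point of length $2$, move the point and also its tangent
direction. The derivative in the directions of $U$ is the restriction map
$H^0(\O_C(3))\to H^0(\O_{Z_x}(3))$. It is injective because $n>9$. The
assertions follow.
\end{proof}

Let $D$ be a divisor, and let $k=k(D)$ be its multiplicity along $B$. The
leading term of the equation of $D$ is a nonzero section
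$$\sigma_D\in H^0(B,\,Sym^k\N^*\otimes\O(D)).$$

Let $u\in\Z^n$ be such that $a$ is an integer. Choose a general point
$(C,p)\in B$, so that $\sigma_D$ does not vanish there, and choose an
origin on $C$. Let $T$ be a copy of $C$, and consider the map
$$t\longmapsto(p_1+u_1t,\dots,p_n+u_nt).$$
Two simultaneous coincidences would impose a nontrivial linear relation on
the $p_i$. Since $p$ is general, the map defines a morphism $T\to B$.

\begin{lem}\label{curve}
The degree of $\O(D)$ on $T$ is $q_D(u)$. Moreover,
$$\N|_T\cong H^1(C,L)\otimes M,$$
where $L=\O_C(3)(-\sum p_i)$ and $M$ is a line bundle of degree
$\Theta(u)$.
\end{lem}
\begin{proof}
Multiplication by $u_i$ has degree $u_i^2$, so $h_i$ has degree $3u_i^2$
on $T$. The points $x_i$ and $x_j$ coincide for $(u_i-u_j)^2$ values of
$t$. At these values their velocities differ, so $T$ meets $\Delta_{ij}$
transversally. This gives the first assertion.

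Let $\Gamma_i\subset T\times C$ be the graph of $t\mapsto p_i+u_it$. By
Lemma \ref{normal}, $\N|_T$ is the first direct image on $T$ of
$\O_C(3)(-\sum\Gamma_i)$. Pull this line bundle back by the automorphism
$(t,z)\mapsto(t,z+at)$. The graphs become those of
$t\mapsto p_i+(u_i-a)t$. The restriction to $\{t\}\times C$ now differs
from $L$ by the point
$$\Big(-9a-\sum(u_i-a)\Big)t=0$$
of $Pic^0(C)$. By the seesaw principle, the bundle is the exterior product
of $L$ and a line bundle $M$ on $T$. Restriction to $T\times\{z\}$ shows
that $M$ has degree $9a^2-\sum(u_i-a)^2$.
\end{proof}

\begin{cor}\label{semidef}
The form $q_D-k(D)\Theta$ is positive semidefinite.
\end{cor}
\begin{proof}
The restriction of $\sigma_D$ to $T$ is a nonzero element of
\begin{equation}\label{lead}
Sym^kH^1(C,L)^*\otimes H^0(T,\O(D)\otimes M^{-k}).
\end{equation}
Hence $q_D(u)\ge k\Theta(u)$. Every rational vector has a multiple to
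which this applies.
\end{proof}

\subsection{The multiplicity along the cubic locus}

The next result removes the correction term in Corollary \ref{semidef}.

\begin{prop}\label{vanish}
Let $n\ge11$. Let $v\in K^\perp\otimes\R$ be dominant with $m_n>0$. If $v$
lies in the radical of $q_D-k(D)\Theta$, then $k(D)=0$.
\end{prop}
\begin{proof}
Assume $k=k(D)>0$. Let $B'$ be the space of pairs $(C,x)$ for which
$x_1,\dots,x_{n-1}$ are distinct points of $C$ and $x_n$ is any point of
their blow-up. Since $n-1\ge10$, it is immersed in $Y$ with codimension
$s-1$. It contains an open set of $B$ as a hypersurface. Let $k'$ be the
multiplicity of $D$ along $B'$. We will prove
\begin{equation}\label{two}
\frac{s-1}{s}\,k\ \le\ k'\ \le\ \frac{s-1}{s+1}\,k.
\end{equation}
As $s\ge2$, this is a contradiction.

To prove the first inequality, let $X$ be the blow-up of $n-1$ general
points on a general cubic $C$. Deform these points along a general arc in
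$(\P^2)^{n-1}$ with parameter $\epsilon$. On the resulting family of
surfaces, the equation of $D$ is $\epsilon^{k'}G$, where $G|_X$ is a
nonzero section of the class $c_n$. The equation of $D$ has multiplicity
at least $k$ at every point of $C\subset X$. So $G|_X$ vanishes to order
at least $k-k'$ along $C$. Thus $c_n-(k-k')C$ is effective.

The class $y=v+m_nK$ is orthogonal to $E_n$. It is dominant and has
non-negative multiplicities. Also $y\cdot C=-y\cdot K=sm_n>0$. By Lemma
\ref{nef}, $y$ is nef on $X$. By (\ref{fiber}) and the hypothesis on $v$,
$$(k-k')\,sm_n\le c_n\cdot y=q_D(E_n,v)=k\,\Theta(E_n,v)=km_n.$$
This is the first inequality.

For the second, note that the radical of $q_D-k\Theta$ is defined over
$\Q$. Since $v\cdot E_n\ne0$, the radical contains an integral vector $u$
with $a\in\Z$ and $u_n\ne a$. On the corresponding curve $T$, the bundle
$\O(D)\otimes M^{-k}$ has degree $0$. By (\ref{lead}) it has a nonzero
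section, so it is trivial. Therefore $\sigma_D|_T$ is a single nonzero
form $\Phi$ of degree $k$ on $H^1(C,L)$, independent of $t$.

At a point of $T$ where the $x_i$ are distinct, the tangent space of $B'$
defines a line $\ell_t$ in the fiber of $\N$. Choose local equations
$\eta_1=\dots=\eta_s=0$ for $B$ such that $B'$ is given by
$\eta_1=\dots=\eta_{s-1}=0$. The equation of $D$ lies in
$(\eta_1,\dots,\eta_{s-1})^{k'}$, and so does its leading term. Hence
$\Phi$ has multiplicity at least $k'$ at the point $[\ell_t]\in\P^{s-1}$.

The line $\ell_t$ is obtained by moving $x_n$ off the cubic. In Lemma
\ref{normal}, it is the image of the summand of $H^0(\O_{Z_x}(3))$
supported at $x_n$. Under the isomorphism of Lemma \ref{curve} and Serre
duality, it is spanned by the functional which evaluates $H^0(C,L^{-1})$
at $p_n+(u_n-a)t$. Since $u_n\ne a$, this point runs through $C$.
Consequently $\Phi$ has multiplicity at least $k'$ along the whole image
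of $C$ under $|L^{-1}|$.

This image is an irreducible curve which spans $\P^{s-1}$. It contains
$s+1$ points in linearly general position. There is a rational normal
curve of degree $s-1$ through these points and a general point of
$\P^{s-1}$. The form $\Phi$ does not vanish identically on it. Hence
$(s+1)k'\le(s-1)k$, and (\ref{two}) is proven.
\end{proof}

\subsection{Semidefinite forms}

\begin{lem}\label{classify}
Let $D$ be a divisor which is not a root divisor. Assume that $q_D$ is
positive semidefinite, and that its radical contains the image of a real
class $v$ with $v^2>0$. Then some translate of $D$ is of type $R$ for a
standard system $R$.
\end{lem}
\begin{proof}
Let $m$ be the least integer such that some translate of $D$ has $d_j=0$
for all $j>m$. Replace $D$ and $v$ by this translate, and write $q=q_D$.
The equation of $D$ involves only $x_1,\dots,x_m$. The only invariant
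hypersurfaces in $(\P^2)^4$ are the collinearity loci, so $m\ge5$. The
form $q$ descends to $V_m=(\Lambda_m\otimes\R)/\R K_m$. By
(\ref{entries}), all this remains true for the $W_m$-translates of $D$.

We have
\begin{equation}\label{nonzero}
q(e,e)>0\qquad\text{for all } e\in W_mE_m.
\end{equation}
Otherwise $E_m$ would be in the radical for some $W_m$-translate, which
would then have $d_m=0$.

The projection of $v$ to $\Lambda_m\otimes\R$ has positive square. If
$m\ge9$, it is not a multiple of $K_m$, so it gives a nonzero element of
the radical in $V_m$. Therefore, if $q$ is definite on $V_m$, then
$m\le8$ and $D$ is of type $\sE_m$.

Assume $q$ is not definite on $V_m$. After a translation by $W_m$, its
radical contains a nonzero dominant vector $y$. This follows from Lemma
\ref{dominant}(i) if $m\ge9$, and from the finiteness of $W_m$ if
$m\le8$. Write $y=\sum y_iE_i$ in $V_m$. Dominance means
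$$y_1\le\dots\le y_m,\qquad y_1+y_2+y_3\ge0.$$
If $y_1\ge0$, then (\ref{positive}) and (\ref{nonzero}) give $q(y,y)>0$.
So $y_1<0$.

Let $c=H-E_1$, and let $G_j=c-E_j$ for $2\le j\le m$. The reflection in
$H-E_1-E_j-E_l$ exchanges $E_l$ with $G_j$ and $E_j$ with $G_l$. It fixes
the $E_i$ with $i\ne1,j,l$. So (\ref{nonzero}) applies to $G_j$, and
(\ref{positive}) gives
\begin{equation}\label{pairs}
q(E_i,E_j)\ge0,\quad q(E_i,G_j)\ge0,\quad q(G_i,G_j)\ge0
\end{equation}
for distinct $i,j\in\{2,\dots,m\}$. In $V_m$, we have
$2E_1=\sum_{j\ge2}E_j-3(E_2+G_2)$. Hence
$$y=(y_2-y_1)E_2-\tfrac32y_1G_2+\sum_{j\ge3}(y_j+\tfrac12y_1)E_j.$$
All coefficients are non-negative, and that of $G_2$ is positive. The
equations $q(y,E_j)=0$ for $j\ge3$ force the coefficients in the last sum
to vanish. By (\ref{nonzero}), the coefficient of $E_2$ is then positive.
So, modulo the radical, $G_2$ is a negative multiple of $E_2$.

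Now (\ref{pairs}) gives $q(E_3,E_2)=q(G_3,E_2)=0$. Adding, $q(c,E_2)=0$.
But $c=E_2+G_2$ is a multiple of $E_2$ modulo the radical. Therefore $c$
lies in the radical.

It follows that $d_j-\mu_{1j}=q(E_j,c)=0$ for $j\ge2$. As a function of
$x_j$, the equation of $D$ thus defines a union of lines through $x_1$.
So $D$ is defined by a polynomial in $a_5,\dots,a_m$. Finally,
$G_j=-E_j$ modulo the radical, and (\ref{pairs}) shows that
$E_2,\dots,E_m$ are mutually orthogonal for $q$. The radical in $V_m$ is
therefore exactly $\R c$, the annihilator of $\sD_{m-1}$. Hence $D$ is of
type $\sD_{m-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{hyper}}

If $D=D_\alpha$, then the form $(\alpha\cdot u)^2$ is periodic, and so is
$\alpha$. Assume that $D$ is neither a root divisor nor a cubic divisor.

Let $\xi^\pm$ be as in Lemma \ref{dominant}, and let $v=\xi^++\xi^-$.
After conjugating $w$ and translating $D$, we may assume $v$ is dominant.
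Its multiplicities are non-negative. Let $m_r$ be the last positive one.
Then $\xi^\pm\cdot E_j=0$ for $j>r$. So $\xi^\pm$ and $v$ lie in
$\Lambda_r\otimes\R$ and are orthogonal to $K_r$. Since $v^2>0$, we have
$r\ge10$.

A power of $w$ preserves $q_D$ and multiplies $\xi^\pm$ by positive
numbers different from $1$. Hence
\begin{equation}\label{null}
q_D(\xi^\pm)=0=\Theta(\xi^\pm).
\end{equation}
By Corollary \ref{semidef}, $\xi^+$ and $\xi^-$ lie in the radical of
$q_D-k(D)\Theta$. So does $v$.

Let $j>r$. By (\ref{fiber}),
$$c_j\cdot v=q_D(E_j,v)=k(D)\,(E_j\cdot v)=0.$$
The class $c_j$ is effective on the blow-up of $n-1$ general points. Its
projection to $\Lambda_r$ is then effective on the blow-up of $r$ general
points, and is orthogonal to $v$. By Lemma \ref{strict}, $d_j=0$.

Thus $D$ is the pull-back of a divisor $D'$ on $Y_r$, and $q_D$ is the
pull-back of $q_{D'}$. Equation (\ref{null}) holds for $D'$, with $r$ in
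place of $n$. As before, $v$ lies in the radical of $q_{D'}-k(D')\Theta$.
If $r\ge11$, Proposition \ref{vanish} gives $k(D')=0$. If $r=10$, then
$k(D')=0$ because $D$ is not a cubic divisor. In both cases $q_D$ is
positive semidefinite, with $v$ in its radical.

By Lemma \ref{classify}, some translate $gD$ is of type $R$. The real span
of $g^{-1}R$ is the annihilator of the radical of $q_D$. It is therefore
preserved by a power of $w$. This span is rational and negative definite,
so a further power of $w$ acts trivially on it. This is case (iii). \qed

\subsection{Proof of Theorem \ref{integrals}}

Consider the countably many pairs $(g,R)$ for which all roots of $g^{-1}R$
are periodic. By Lemma \ref{cross}, $g^{-1}\K(R)\subset F$ for each of
them.

Conversely, let $f\in F$ be nonconstant. For $t\in\C$, a power of $w$
permutes the finitely many components of the zero divisor of $f-t$. These
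components are therefore periodic. There are only countably many root
divisors and cubic divisors. By Theorem \ref{hyper}, there is a pair
$(g,R)$ such that $gf$ is constant on infinitely many divisors of type
$R$. Let $z$ be one of the coordinates $a_j,b_j$ which does not belong to
$\K(R)$. The vector field $\partial/\partial z$ is tangent to all these
divisors. So $\partial(gf)/\partial z$ vanishes on infinitely many
divisors, and is zero. Hence $gf\in\K(R)$.

Thus $F$ is the union of $\C$ and the fields $g^{-1}\K(R)$. Since every
standard system contains $\sD_4$, the first assertion follows. As a
subfield of $\K$, the field $F$ is finitely generated over $\C$. The span
of a finite set of generators is not a countable union of proper
subspaces. Therefore $F$ is equal to one of the fields in the union. \qed

\section{Dense orbits and examples}

\subsection{Dense orbits}

\begin{cor}\label{dense}
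Let $n\ge10$ and $w\in W_n$. The following are equivalent.
\begin{enumerate}
\item[(i)] The $w$-orbit of a very general point set is Zariski dense in
the moduli space.
\item[(ii)] The element $w$ has no first integral.
\item[(iii)] The element $w$ is hyperbolic, and no translate of $\sD_4$
consists of periodic roots.
\end{enumerate}
\end{cor}
\begin{proof}
The equivalence of (i) and (ii) is the theorem of [A-C]. If $f$ is a
nonconstant periodic function, then some elementary symmetric function of
its orbit is a first integral. By Theorem \ref{integrals}, it remains to
find a nonconstant periodic function when $w$ has spectral radius $1$.

This is clear if $w$ has finite order. Otherwise, after passing to a
power, $w$ is unipotent and $w^NH/N^2$ converges to a nonzero rational
isotropic class $y\in K^\perp\otimes\Q$ fixed by $w$. All translates of
$y$ have non-negative multiplicities, and their degrees are positive with
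bounded denominators. Choosing a translate of least degree, we may assume
$y$ is dominant. The equations $\sum m_i=3d$ and $\sum m_i^2=d^2$ give
$$d^2\le m_1^2+m_2^2+m_3(3d-m_1-m_2),$$
that is,
$$d(d-3m_3)\le m_1(m_1-m_3)+m_2(m_2-m_3).$$
On the other hand, $d-3m_3\ge(m_1-m_3)+(m_2-m_3)$ and $d>m_1$. Hence
$m_1=m_2=m_3=d/3$ and equality holds throughout. So $y$ is a multiple of
$-K_9$.

The stabilizer of a dominant vector is generated by the simple reflections
which fix it [Hu, 5.13]. Here these are the $s_i$ with $i\ne9$. Each of
them preserves the $j$-invariant of the cubic through $x_1,\dots,x_9$.
\end{proof}

\begin{cor}
Let $G\subset W$ be a subgroup which contains a hyperbolic element. Then
$\K^G\ne\C$ if and only if some translate of $\sD_4$ has a finite
$G$-orbit.
\end{cor}
\begin{proof}
If a translate of $\sD_4$ has a finite orbit, then so does its cross-ratio
by Lemma \ref{cross}. Taking symmetric functions gives a nonconstant
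invariant. Conversely, let $D$ be a component of a very general level set
of a nonconstant invariant. Then $D$ is fixed by a subgroup of finite
index in $G$, and falls under case (iii) of Theorem \ref{hyper}. This
subgroup preserves the radical of $q_D$, and hence the negative definite
span of $g^{-1}R$.
\end{proof}

\subsection{Examples}

Let $w$ be a Coxeter element of $W_n$, with $n\ge10$. McMullen has shown
that $w$ is hyperbolic and has no periodic roots [M, Section 2]. By
Corollary \ref{dense}, a quadratic transformation followed by a cyclic
shift has a Zariski dense orbit for every $n\ge10$.

Next, let $w\in W_{10}$ have no nonzero periodic class in
$K_{10}^\perp\subset\Lambda_{10}$. The Coxeter element of $W_{10}$ is an
example, since its characteristic polynomial on this lattice is Lehmer's
polynomial. Regard $w$ as an element of $W_n$. Its periodic classes in
$K^\perp$ are
$$bK_{10}+\sum_{j>10}e_jE_j\qquad\text{with }\ b+\sum_{j>10}e_j=0.$$
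They form a root lattice of type $\mathsf A_{n-10}$, which contains no
$\sD_4$. So the orbit remains dense when any number of additional very
general points are carried along by the same Cremona transformations.

Finally, let $n=10$, and consider the root
$$\theta=3H-E_1-\dots-E_7-2E_8.$$
The roots $\theta,\alpha_8,\alpha_9$ are orthogonal to $\sE_7$. They
satisfy $\theta\cdot\alpha_8=2$, $\alpha_8\cdot\alpha_9=1$ and
$\theta\cdot\alpha_9=0$. Let $w$ be the product of the three reflections.
On the span of these roots, it has characteristic polynomial
$(t+1)(t^2-3t+1)$. So $w$ is hyperbolic. By Lemma \ref{cross}, it has the
six independent first integrals $a_5,b_5,a_6,b_6,a_7,b_7$.

These generate all periodic functions. Indeed, the periodic classes in
$K^\perp$ have rank $8$, and $\K(\sD_k)$ has transcendence degree at most
$5$ for $k\le8$. The system $R$ in Theorem \ref{integrals} is therefore
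$\sE_7$ or $\sE_8$. The orthogonal complement of $\sE_8$ in $K^\perp$ is a
unimodular hyperbolic plane, which has only finitely many isometries. So
$R=\sE_7$, and $F$ has transcendence degree $6$. As $\K(\sE_7)$ is
algebraically closed in $\K$, we conclude that $F=\K(\sE_7)$.

Two questions are not answered by these methods. Periodic subvarieties of
codimension greater than one have not been classified. Also, the dense
orbits found here are those of very general complex points. We do not
prove that there is a dense orbit defined over $\overline{\Q}$.

\end{document}
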